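\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\conv}{conv}

\title[Rational sections of Okounkov bodies]{Convex sets appearing as rational sections of Okounkov bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

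\begin{abstract}
K\"uronya, Lozovanu and Maclean proved that only countably many convex bodies are Okounkov bodies of big line bundles. They asked which bodies these are, and treated the case of surfaces. We first make their countability theorem effective: a single algorithm approximates all these bodies, from inside and from outside, to any precision. We then determine exactly which sets are cut out on Okounkov bodies by rational affine subspaces. They are the compact convex sets defined by a recursively enumerable system of rational linear inequalities. Every such set in $\R^d$ is, up to translation, a face of the Okounkov body of an ample line bundle on a smooth rational variety of dimension $d+11$.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a smooth complex projective variety $X$ of dimension $n$ and an admissible flag on it, that is, a chain
\[
Y_\bullet\ :\ X=Y_0\supset Y_1\supset\dots\supset Y_n
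\]
in which $Y_i$ is a smooth irreducible subvariety of codimension $i$. Successive orders of vanishing along the $Y_i$ attach a vector $\nu(D')\in\Q^n$ to each effective $\Q$-divisor $D'$. The Okounkov body of a big $\Q$-divisor $D$ is
\[
\Delta_{Y_\bullet}(X;D)\ =\ \overline{\{\nu(D')\mid D'\geq0,\ D'\sim_\Q D\}}\ \subset\ \R^n .
\]
It was introduced by Lazarsfeld and Musta\c t\u a \cite{LM} and by Kaveh and Khovanskii \cite{KK}, following Okounkov \cite{Ok}. It is a convex body of Euclidean volume $\vol_X(D)/n!$. We often write it as $\Delta(D)$, and we denote the coordinates on $\R^n$ by $t_1,\dots,t_n$.

If incomplete graded linear series are allowed, every convex body occurs after translation and scaling \cite[Proposition 1.17]{LM}. Complete linear series behave differently. K\"uronya, Lozovanu and Maclean \cite[Theorem A]{KLM} proved that big line bundles give only countably many bodies. Their argument uses Hilbert schemes and places no restriction on any individual body. Our first result, proved in Section 1, supplies such a restriction in every dimension.

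\begin{theoremA}
The Okounkov bodies of big line bundles on smooth complex projective varieties of dimension $n$ can be arranged in a sequence $(\Delta_i)_{i\in\N}$ with the following property. There is an algorithm which, given $i$ and a rational number $\epsilon>0$, returns rational polytopes $P\subseteq\Delta_i\subseteq Q$ at Hausdorff distance at most $\epsilon$ from each other.
\end{theoremA}

The inner approximations come from the definition. The outer ones come from the proof of Fujita's approximation theorem by Demailly, Ein and Lazarsfeld \cite{DEL}. Other algorithmic questions on the positivity of line bundles are studied by Yasuda \cite{Ya}.

The problem of characterising the bodies $\Delta_i$ was raised in \cite{KLM}. On surfaces they are polygons whose vertices have rational or quadratic coordinates \cite[Theorem B and Proposition 2.2]{KLM}, and Ro\'e and Szemberg \cite{RS} relate the number of vertices to the Picard number. In higher dimension, suitable flags give rational polytopes for finitely generated divisors \cite{AKL}, while non-polyhedral examples are given in \cite[Section 6.3]{LM}, \cite[Section 3]{KLM} and \cite{FS}.

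We solve the problem in the form that it takes when one is allowed to intersect with rational subspaces. A \emph{rational section} of $\Delta\subset\R^n$ is a set $\iota^{-1}(\Delta)\subset\R^d$, where $\iota:\R^d\to\R^n$ is an injective affine map with rational coefficients. A compact convex set $K\subset\R^d$ is \emph{effectively closed} if some algorithm lists rational affine functions $\ell_1,\ell_2,\dots$ such that
\[
K=\{\xi\in\R^d\mid \ell_j(\xi)\geq0\text{ for all }j\}.
\]
Nothing is assumed about the speed of the algorithm or the rate of convergence.

\begin{theoremB}
For a non-empty compact convex set $K\subset\R^d_+$ the following conditions are equivalent.
\begin{enumerate}
\item $K$ is effectively closed.
\item $K$ is a rational section of the Okounkov body of a big line bundle on a smooth projective variety, with respect to an admissible flag.
\item There are a smooth projective rational variety $X$ of dimension $d+10$, an admissible flag $Y_\bullet$ and a big $\Q$-divisor $D$ such that
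\[
\Delta_{Y_\bullet}(X;D)\cap\{t_1=0\}=\{0\}\times K\times\{0\}^9 .
\]
\item There are a smooth projective rational variety $X$ of dimension $d+11$, an admissible flag $Y_\bullet$ and an ample line bundle $A$ such that the maximum $\mu$ of $t_1$ on $\Delta_{Y_\bullet}(X;A)$ is rational and
\[
\Delta_{Y_\bullet}(X;A)\cap\{t_1=\mu,\ t_2=0\}=\{(\mu,0)\}\times K\times\{0\}^9 .
\]
\end{enumerate}
\end{theoremB}

The sets in (3) and (4) are faces of the Okounkov body. Thus the restriction on rational sections which follows from Theorem A is the only one, even for ample line bundles on rational varieties. The statement is modelled on Higman's description of the finitely generated subgroups of finitely presented groups \cite{Hi}. By Tarski's decision procedure, it applies to every compact convex set which is semialgebraic over $\Q$. For $d=1$ it identifies the numbers that take the place of the quadratic irrationals of \cite{KLM}.

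\begin{corollaryC}
A segment $[0,\theta]$ is a rational section of the Okounkov body of a big line bundle if and only if $\theta$ is the infimum of a computable sequence of rational numbers. In particular, some ample line bundle on a smooth rational variety of dimension $12$ has an Okounkov body with a non-computable extreme point and an undecidable set of rational points.
\end{corollaryC}

The main work is the implication $(1)\Rightarrow(3)$. In Section 2 we study polynomials subject to conditions along a finite configuration of lines in $\A^n$. Vanishing along one line forces vanishing along the lines that meet it, and we determine the asymptotic multiplicities which result. Passing round a loop of lines transforms exponents by an affine map. In Section 3 we arrange for these maps to imitate a given finite set of matrices, so that finitely many conditions on the polynomials produce one inequality for each product of the matrices. In Section 4 we encode an arbitrary algorithm in such products.

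Several earlier ideas lie behind this construction. Gluing toric pieces with monodromy is familiar from cusp singularities \cite{Ts}, and base loci governed by an infinite iteration appear in Lesieutre's examples \cite{Le14,Le15}. The encoding of computations in matrix products is classical, see for instance \cite{Pa}, and we use Minsky's two-counter machines \cite{Mi}. For a different purpose, computations are encoded in self-similar convex sets in \cite{HS}.

We do not characterise the Okounkov bodies themselves in a fixed dimension $n\geq3$, and we do not know the best constant in (3). Remark \ref{sharp} shows that it lies between $2$ and $10$.

\section{Computability of Okounkov bodies}

The aim of this section is Theorem A. We first bound the volume from above by computable numbers, and then turn this bound into an outer approximation of the body.

\begin{lemma}\label{degree}
Let $L$ be a big divisor and $A$ a very ample divisor on a smooth projective variety $X$ of dimension $n$. Choose an integer $b\geq0$ such that $bA-K_X$ is globally generated, and set $B=(b+n+2)A$. For every $k\geq1$ the linear series $|kL+B|$ maps $X$ birationally onto its image, and the degree $d_k$ of the image satisfies
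\[
k^n\vol_X(L)\leq d_k\leq\vol_X(kL+B).
\]
In particular $d_k/k^n$ tends to $\vol_X(L)$.
\end{lemma}

\begin{proof}
We follow \cite{DEL}. Let $\mathcal J=\mathcal J(\|kL\|)$ be the asymptotic multiplier ideal. We use two of its standard properties \cite[Sections 11.1 and 11.2]{La}. By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathcal J\otimes\OO_X(kL+B-A)$ is globally generated. By subadditivity, the base ideal of $|jkL|$ is contained in $\mathcal J^j$ for all $j\geq1$.

The first property shows that $kL+B-A$ has a non-zero section, so $|kL+B|$ is birational. It also shows that the base ideal $\mathfrak b$ of $|kL+B|$ contains $\mathcal J$. On a resolution $p:X'\to X$ of $\mathfrak b$ write $p^*(kL+B)=M+F$, where $F$ is the fixed part. Then $d_k=(M^n)\leq\vol_X(kL+B)$. By the second property, every section of $jkL$ vanishes along $jF$. As $B$ is effective up to linear equivalence, this gives $h^0(X,jkL)\leq h^0(X',jM)$ for all $j$, and hence $\vol_X(kL)\leq(M^n)$. The last assertion follows from the continuity of the volume.
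\end{proof}

\begin{lemma}\label{outer}
Let $\Delta\subset\R^n$ be a convex body. Let $P_k\subseteq\Delta$ be $n$-dimensional rational polytopes converging to $\Delta$, and let $V_k\geq\vol(\Delta)$ be rational numbers converging to $\vol(\Delta)$. Then
\[
Q_k=\{z\in\R^n\mid\vol(\conv(P_k\cup\{z\}))\leq V_k\}
\]
is a rational polytope which contains $\Delta$ and can be computed from $P_k$ and $V_k$. The $Q_k$ converge to $\Delta$.
\end{lemma}

\begin{proof}
For each facet $F$ of $P_k$, let $\ell_F(z)$ be the signed volume of the pyramid with base $F$ and apex $z$, taken to be negative inside $P_k$. It is a rational affine function of $z$, and
\[
\vol(\conv(P_k\cup\{z\}))=\vol(P_k)+\sum_F\max(0,\ell_F(z)).
\]
Hence $Q_k$ is a computable rational polytope, and it clearly contains $\Delta$. If the $Q_k$ did not converge to $\Delta$, then by convexity infinitely many of them would contain a point at distance exactly $\epsilon$ from $\Delta$, for some fixed $\epsilon>0$. An accumulation point $z$ of these points would satisfy $z\notin\Delta$ and $\vol(\conv(\Delta\cup\{z\}))\leq\vol(\Delta)$, which is impossible.
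\end{proof}

\begin{proof}[Proof of Theorem A]
Every triple $(X,Y_\bullet,L)$ is defined over a finitely generated field $\mathbb F$ of characteristic zero. It is therefore described by finite data: a presentation of $\mathbb F$, and homogeneous equations over $\mathbb F$ for $X$, for the $Y_i$, and for two effective divisors with difference $L$. Arithmetic in $\mathbb F$ is computable. Using Gr\"obner bases one can decide whether such data define a smooth, geometrically irreducible variety with an admissible flag and a divisor. One can also compute bases of spaces of sections, the valuation $\nu$ of a given section, an integer $b$ as in Lemma \ref{degree}, and the degrees $d_k$.

If two elements of a basis of $H^0(X,jL)$ have the same valuation, subtracting a suitable multiple of one from the other increases the valuation of the latter. Since $\nu$ takes finitely many values on $H^0(X,jL)$, we reach in this way a basis with distinct valuations. These form the set $\Gamma_j$ of all values of $\nu$, over $\mathbb F$ and also over $\C$ for any embedding $\mathbb F\subset\C$. So we can compute
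\[
P_k=\conv\Big(\bigcup_{j\leq k}\tfrac1j\Gamma_j\Big).
\]
The divisor $L$ is big exactly when some $P_k$ has dimension $n$. Running these computations in parallel for all finite data, we list the data for which $L$ is big. Let $\Delta_i$ be the Okounkov body of the $i$-th entry.

For this entry, Lemma \ref{degree} allows us to apply Lemma \ref{outer} with $V_k=d_k/(n!\,k^n)$. We compute $P_k$ and $Q_k$ for increasing $k$, and stop when all vertices of $Q_k$ are within $\epsilon$ of $P_k$.
\end{proof}

\section{Linear series with conditions along lines}

We now introduce the linear series from which our examples are built. Let $n\geq3$. For a vector $u$ we write $|u|$ for the sum of its coordinates, and we order vectors coordinatewise. The \emph{slopes} of an affine function are the coefficients of its linear part.

A \emph{network} consists of $N\geq1$ lines in $\A^n$, a function $\delta_C:\R^{n-1}\to\R$ for each of these lines $C$, and a positive integer $H$, subject to the following conditions.
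\begin{enumerate}
\item[(N1)] Each line is parallel to a coordinate axis, and no three lines pass through one point.
\item[(N2)] Each $\delta_C$ is the minimum of finitely many rational affine functions, all of whose slopes are at least $N$.
\item[(N3)] $\delta_C(u)\geq NH$ whenever $u\geq0$ and $|u|\geq H$.
\end{enumerate}
A point where two of the lines meet is a \emph{node}. When a line $C$ is under discussion, $x$ denotes the coordinate along $C$, and $y=(y_1,\dots,y_{n-1})$ denotes the other coordinates, translated so as to vanish on $C$. Every polynomial has an expansion
\[
f=\sum_{u\in\N^{n-1}}f_{C,u}(x)\,y^u .
\]
Let $R_k$ be the space of polynomials $f$ of degree at most $kNH$ in each variable such that
\[
\deg f_{C,u}\leq k\,\delta_C(u/k)\quad\text{whenever }f_{C,u}\neq0 .
\]
The $\delta_C$ are concave, so $R_kR_{k'}\subseteq R_{k+k'}$.

Let $p=C\cap C'$ be a node, and let $u\in\R^{n-1}_+$ and $a\geq0$. Take the exponent vector of the formal monomial $y^u(x-x(p))^a$ and delete the exponent of the coordinate along $C'$. This gives an exponent vector for $C'$, which we call $\tau_{C,p}(u,a)$. We say that a family of sets $S_C\subseteq\R^{n-1}_+$ is \emph{consistent} if for every $C$ and every $u\in S_C$ there are numbers $a_p\geq0$, one for each node $p=C\cap C'$ on $C$, with
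\[
\sum_pa_p\leq\delta_C(u)\qquad\text{and}\qquad\tau_{C,p}(u,a_p)\in S_{C'} .
\]

A union of consistent families is consistent, so there is a largest one, which we denote by $(\Sigma_C)$. Consistency is preserved by taking closures and by adding $\R^{n-1}_+$ to every set. Hence $\Sigma_C$ is closed and $\Sigma_C+\R_+^{n-1}=\Sigma_C$. By (N3), the choice $a_p=H$ shows that
\begin{equation}\label{safe}
\{u\geq0\mid\delta_C(u)\geq NH\}\subseteq\Sigma_C .
\end{equation}
For $u\geq0$ we can therefore define
\[
a_{C,p}(u)=\min\{a\geq0\mid\tau_{C,p}(u,a)\in\Sigma_{C'}\}\in[0,H].
\]
This function is non-increasing and lower semicontinuous, and
\begin{equation}\label{budget}
\sum_pa_{C,p}(u)\leq\delta_C(u)\quad\text{for all }u\in\Sigma_C .
\end{equation}

\begin{proposition}\label{network}
There are a smooth projective variety $X_0$ containing $\A^n$ as a dense open set, and a big $\Q$-divisor $D_0$ supported on $X_0\setminus\A^n$, such that $H^0(X_0,kD_0)=R_k$ for all sufficiently divisible $k$. For each line $C$ the following hold.
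\begin{enumerate}
\item If $f\in R_k$ and $f_{C,u}\neq0$, then $u/k\in\Sigma_C$, and $\ord_pf_{C,u}\geq k\,a_{C,p}(u/k)$ at every node $p\in C$.
\item $\inf\{\mult_C(f)/k\mid k\geq1,\ 0\neq f\in R_k\}=\min\{|u|\mid u\in\Sigma_C\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $Z=(\PP^1)^n$ and $L=NH\sum_i\{x_i=\infty\}$. The closure $\overline C$ of a line has one point $\infty_C$ at infinity, and these points are distinct. In the local coordinates $(1/x,y)$ at $\infty_C$, the condition imposed by $C$ on a section of $kL$ says that all its exponents lie in $k\Pi_C$, where
\[
\Pi_C=\{(a,u)\in\R^n_+\mid a+\delta_C(u)\geq NH\}.
\]
This rational polyhedron is stable under addition of $\R^n_+$, and its complement in $\R^n_+$ is bounded. Thus $R_k=H^0(Z,\mathfrak a_k(kL))$, where the ideal sheaf $\mathfrak a_k$ is monomial at the points $\infty_C$ and trivial elsewhere. Choose $k_0$ such that all the $k_0\Pi_C$ have integral vertices. Then $\mathfrak a_{jk_0}$ is the integral closure of $\mathfrak a_{k_0}^j$. We take for $X_0$ a resolution of $\mathfrak a_{k_0}$ which is an isomorphism over $\A^n$. We take for $D_0$ the pull-back of $L$ minus $1/k_0$ times the divisor of $\mathfrak a_{k_0}$.

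Let $J$ be the product of the ideal sheaves $\mathcal I_{\overline C}$. By (N3) we have $J^{kH}\subseteq\mathfrak a_k$. Each sheaf $\mathcal I_{\overline C}(1,\dots,1)$ is globally generated. Its sections define a birational map, since they include $y_1$, $y_2$, $xy_1$ and the $y_1y_j$ with $j\geq2$. Taking products, we see that $J^{kH}(kL)$ has the same two properties. In particular $D_0$ is big.

For (1), fix $f\in R_k$ and let $S_C=\{u/k\mid f_{C,u}\neq0\}$. If $f_{C,u}$ vanishes to order $b_p$ at the node $p=C\cap C'$, then $y^u(x-x(p))^{b_p}$ occurs in the Taylor expansion of $f$ at $p$. Hence $\tau_{C,p}(u/k,b_p/k)\in S_{C'}$. Moreover $\sum_pb_p\leq\deg f_{C,u}\leq k\delta_C(u/k)$. So the family $(S_C)$ is consistent. This proves (1), and also the inequality $\geq$ in (2).

For the reverse inequality, fix a multiple $k$ of $k_0$ and write $\mathbf 1=(1,\dots,1)$. For each line $C$, let $I_C$ be the ideal sheaf, trivial away from $\overline C$, generated by the monomials $y^u$ with
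\[
|u|\geq kH\qquad\text{or}\qquad u\in k\Sigma_C+\mathbf 1 .
\]
Set $I=\mathfrak a_k\cap\bigcap_CI_C$. Since $I\supseteq J^{kH}$, the sheaf $I(kL)$ is generated by global sections away from the curves $\overline C$.

Next we produce sections near $\overline C$. Given one of the generators $y^u$ of $I_C$, define an integer $b_p$ for each node $p=C\cap C'$. If $|u|\geq kH$, put $b_p=kH$. Otherwise $u=ku^\circ+\mathbf 1$ with $u^\circ\in\Sigma_C$, and we put
\[
b_p=\min\big(kH,\ \lceil k\,a_{C,p}(u^\circ)\rceil+1\big).
\]
In both cases $\tau_{C,p}(u,b_p)$ is the exponent of a generator of $I_{C'}$, and $\sum_pb_p\leq kNH$. We also have $\sum_pb_p\leq k\delta_C(u/k)$. In the first case this is (N3). In the second case \eqref{budget} and (N2) give
\[
\sum_pb_p\leq k\delta_C(u^\circ)+2N\leq k\delta_C(u^\circ)+(n-1)N\leq k\delta_C(u/k).
\]
It follows that $y^u\prod_p(x-x(p))^{b_p}$ is a section of $I(kL)$ on a neighbourhood of $\overline C$. These sections generate $I(kL)$ at a general point of $C$.

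Let $X'\to Z$ be a resolution of $I$, and let $M$ be the pull-back of $kL$ minus the divisor of $I$. We claim that $M$ is nef. It is relatively generated over $Z$, so it has non-negative degree on contracted curves. If an irreducible curve is not contracted, the last two paragraphs give a section of $M$ on a neighbourhood of the curve which does not vanish identically on it. This proves the claim. Furthermore $M$ is big, because $I\supseteq J^{kH}$.

By Kodaira's lemma there is an effective divisor $E$ such that $M-E/j$ is ample for all large $j$. Hence there are effective $\Q$-divisors, $\Q$-linearly equivalent to $M$, on which the divisorial valuation $\mult_C$ is arbitrarily small. Sections of $jM$ belong to $R_{jk}$, so the infimum in (2) is at most
\[
\frac{\mult_C(I_C)}k\ \leq\ \min_{u\in\Sigma_C}|u|+\frac{2(n-1)}k .
\]
Letting $k$ grow finishes the proof.
\end{proof}

We shall use networks in which lines that meet have consecutive directions modulo $n$. If $C$ is parallel to the $x_i$-axis and meets a line $C'$ parallel to the $x_{i+1}$-axis, we write $C\to C'$. We then call $C$ a \emph{predecessor} of $C'$, and $C'$ a \emph{successor} of $C$. We list the coordinates $y$ of $C$ in the cyclic order $i+1,\dots,i-1$. With this convention, at $p=C\cap C'$ we have
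\[
\tau_{C,p}(u,a)=(u_2,\dots,u_{n-1},a),\qquad\tau_{C',p}(u,a)=(a,u_1,\dots,u_{n-2}).
\]

Suppose that each line $C$ carries an affine function $\beta_C$ on $\R^{n-1}$ with positive slopes, the last of which we call $\kappa_C$. Define affine maps $\phi_C$ and $F_C$ by
\[
F_C(u)=(u_2,\dots,u_{n-1},\phi_C(u)),\qquad\beta_C(F_C(u))=u_1 .
\]
Suppose further that, for every $C$ and certain functions $g_C\geq0$,
\begin{equation}\label{directed}
\delta_C=\beta_C+\sum_{C\to C'}\phi_{C'}-g_C
\qquad\text{and}\qquad
\sum_{C\to C'}\frac1{\kappa_{C'}}\leq\frac12 .
\end{equation}
We set $h_C(u)=\beta_C(u)-\sum_pa_{C,p}(u)$, where $p$ runs over the nodes at which $C$ meets a predecessor. The next lemma shows that points where $h_C$ vanishes are carried along the network by the maps $F_{C'}$.

\begin{lemma}\label{tight}
Under these hypotheses $h_C\geq0$ on $\Sigma_C$. If $u\in\Sigma_C$ and $h_C(u)=0$, then $g_C(u)=0$, and for every successor $C'$ of $C$, with $p=C\cap C'$, we have
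\[
a_{C,p}(u)=\phi_{C'}(u),\qquad F_{C'}(u)\in\Sigma_{C'},\qquad h_{C'}(F_{C'}(u))=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{budget} and \eqref{directed}, every $u\in\Sigma_C$ satisfies
\begin{equation}\label{first}
h_C(u)\geq g_C(u)+\sum_{C\to C'}\big(a_{C,p}(u)-\phi_{C'}(u)\big),
\end{equation}
where $p=C\cap C'$ in each term. Suppose that $u$ is a minimal element of $\Sigma_C$. Put $u'=(u_2,\dots,u_{n-1},a_{C,p}(u))\in\Sigma_{C'}$. Minimality gives $a_{C',p}(u')=u_1$, and therefore
\begin{equation}\label{second}
h_{C'}(u')\leq\beta_{C'}(u')-u_1=\kappa_{C'}\big(a_{C,p}(u)-\phi_{C'}(u)\big).
\end{equation}

Each $h_C$ is strictly increasing and bounded below on $\R^{n-1}_+$, and every element of $\Sigma_C$ lies above a minimal one. So the infimum $h_*$ of $h_C(u)$, over all $C$ and all $u\in\Sigma_C$, is finite and can be taken over minimal elements. Now \eqref{first} and \eqref{second} give $h_*\geq\frac12\min(h_*,0)$, whence $h_*\geq0$.

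If $h_C(u)=0$, then $u$ is minimal by strict monotonicity. By \eqref{second}, all the terms on the right of \eqref{first} are non-negative, so they all vanish. Then $u'=F_{C'}(u)$, and \eqref{second} gives $h_{C'}(u')=0$.
\end{proof}

\section{Okounkov bodies with prescribed faces}

In this section we realise convex sets that are defined by products of matrices. Let $G$ be a finite directed graph, possibly with loops and multiple edges, and with two marked vertices $q_0$ and $q_1$. Suppose that each edge $e$ carries a matrix $A_e\in\mathrm{GL}_r(\Q)$ of positive determinant. For a path $\gamma=(e_1,\dots,e_j)$, in which edges may be repeated, put $A_\gamma=A_{e_j}\cdots A_{e_1}$. Let $\iota:\R^d\to\R^r$ be an injective rational affine map, where $d\geq1$, and let $\sigma$ be a rational linear form on $\R^r$. Set
\begin{equation}\label{K}
K=\{\xi\in[0,1]^d\mid\sigma(A_\gamma\iota(\xi))\geq0\text{ for all paths $\gamma$ from $q_0$ to $q_1$}\}.
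\end{equation}

\begin{proposition}\label{faces}
There are a smooth projective rational variety $X$ of dimension $n=r+3$, an admissible flag $Y_\bullet$ and a big $\Q$-divisor $D$ such that
\[
\Delta_{Y_\bullet}(X;D)\cap\{t_1=0\}=\{0\}\times K\times\{0\}^{n-d-1}.
\]
\end{proposition}

We need one fact from linear algebra. Call an ordered $(m+1)$-tuple of affine functions on $\R^m$ \emph{positive} if their linear parts are the vertices of a simplex with the origin in its interior. The \emph{orientation} of the tuple is that of this simplex.

\begin{lemma}\label{chain}
Let $P$ and $P'$ be positive tuples of rational affine functions with the same orientation. For every large integer $h$ there are rational tuples $P=P_0,P_1,\dots,P_h=P'$ such that any $m+1$ consecutive terms of the concatenated sequence $P_0P_1\cdots P_h$ form a positive tuple.
\end{lemma}

\begin{proof}
Only linear parts matter. A positive tuple consists of a basis $p_1,\dots,p_m$, preceded by a combination of the $p_i$ with negative coefficients. Its orientation is that of the basis. So the positive tuples of one orientation form a connected open set. Join $P$ to $P'$ by a path in this set, and choose rational tuples $P_i$ near closely spaced points of the path. By compactness we can do this so that $P_i$ stays positive when any of its entries are replaced by the corresponding entries of $P_{i+1}$. Any $m+1$ consecutive terms of the sequence are a permutation of such a tuple. Finally, $h$ can be increased by repeating a tuple.
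\end{proof}

\begin{proof}[Proof of Proposition \ref{faces}]
Put $m=r+1=n-2$ and $\Omega=[0,1]^m$. We denote points of $\R^m$ by $s$.

\smallskip
\emph{Step 1: affine contractions.}
Add to $G$ a new vertex $o$ and an edge $e_o$ from $o$ to $q_0$, carrying the identity matrix. If three or more edges end at a vertex $q$, redirect two of them to a new vertex, and join this vertex to $q$ by an edge carrying the identity. Repeating this, we may assume that at most two edges end at each vertex. The set $K$ is now defined by the paths from $o$ to $q_1$. Give each edge a sign $\varepsilon(e)=\pm1$, in such a way that distinct edges with the same endpoint have opposite signs.

Consider the affine functions
\[
v_1=v_n=m-|s|,\qquad v_{j+1}=s_j\quad(1\leq j\leq m).
\]
They are non-negative on $\Omega$, and the tuples $(v_1,\dots,v_{n-1})$ and $(v_2,\dots,v_n)$ are positive. Choose rational affine functions $w_+$ and $w_-$ vanishing at the centre of $\Omega$. We take their linear parts to be independent, and so close to that of $v_{m+1}$ that both tuples $(w_\pm,v_1,\dots,v_m)$ are positive. Near the centre we can then find rational points $z_\pm$, with compact neighbourhoods $\Omega_\pm\subset\Omega$, such that
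\begin{equation}\label{signs}
0\leq w_\pm\leq\tfrac12\quad\text{and}\quad w_\mp<0\qquad\text{on }\Omega_\pm .
\end{equation}

Choose rational affine coordinates $(\chi,\pi):\R^m\to\R\times\R^r$ with $\chi(z_\pm)=\pm1$ and $\pi(z_\pm)=0$. For a rational number $\rho>0$, define $T_e:\R^m\to\R^m$ by
\[
\chi\circ T_e=\varepsilon(e)+\rho\chi,\qquad\pi\circ T_e=\rho A_e\pi .
\]
Since $d<m$, there is an orientation-preserving rational affine automorphism $U$ of $\R^m$ with $\pi(U(\xi,0))=\iota(\xi)$ for $\xi\in\R^d$. We replace $T_{e_o}$ by $T_{e_o}\circ U$. All the $T_e$ preserve orientation, and we fix $\rho$ so small that $T_e(\Omega)\subseteq\Omega_{\varepsilon(e)}$ for every $e$. If $\gamma$ is a path of length $j\geq1$ starting at $o$, the composite map $T_\gamma$ satisfies $\pi(T_\gamma(\xi,0))=\rho^jA_\gamma\iota(\xi)$. With $\psi=\sigma\circ\pi$ we obtain
\begin{equation}\label{K2}
K=\{\xi\in[0,1]^d\mid\psi(T_\gamma(\xi,0))\geq0\text{ for all paths $\gamma$ from $o$ to $q_1$}\}.
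\end{equation}

For each edge $e$ we now choose a multiple $l=l(e)\geq2n$ of $n$ and rational affine functions $v_{e,1},\dots,v_{e,l+n}$. We require that they are non-negative on $\Omega$, that any $n-1$ consecutive ones form a positive tuple, and that
\[
v_{e,j}=v_j,\qquad v_{e,l}=w_{\varepsilon(e)}\circ T_e,\qquad v_{e,l+j}=v_j\circ T_e\qquad(1\leq j\leq n).
\]
To find them, apply Lemma \ref{chain} to
\[
P=(v_2,\dots,v_n),\qquad P'=(w_{\varepsilon(e)},v_1,\dots,v_m)\circ T_e .
\]
These have the orientations of the two cyclic shifts of $(v_1,\dots,v_{m+1})$ by one place, so their orientations agree. If $P_0$ begins at the index $2$, then $P_h$ begins at $l=2+h(n-1)$, which is a multiple of $n$ when $h\equiv2\bmod n$. The constant terms of the intermediate functions are at our disposal, and we use them to ensure non-negativity.

\smallskip
\emph{Step 2: the lines.}
Subdivide each edge $e$ into $l(e)/n$ edges. The new graph has no loops and no repeated edges. Label its vertices by distinct integers. To an edge from $q$ to $q'$ in this graph we attach the $n$ lines
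\[
L_i(q,q')=\{(q',\dots,q',\ast,q,\dots,q)\}\subset\A^n,
\]
where the free coordinate $\ast$ is in position $i$. The first line depends only on $q$, and the last only on $q'$.

For $i<j$, the lines $L_i(q,q')$ and $L_j(\tilde q,\tilde q')$ meet exactly when the following three conditions hold: $q'=\tilde q'$ if $i>1$; $q=\tilde q'$ if $j>i+1$; and $q=\tilde q$ if $j<n$. As there are no loops, only two possibilities remain. Either $j=i+1$ and both lines are attached to one edge, or $(i,j)=(1,n)$ and $q=\tilde q'$. So lines that meet have consecutive directions modulo $n$. Since $n\geq4$, no three lines pass through one point, and (N1) holds.

Each edge $e$ of $G$ thus gives a chain of lines
\[
C_{e,1}\to C_{e,2}\to\dots\to C_{e,l(e)} .
\]
Edges with the same starting point share their first line, and edges with the same endpoint share their last line. If $e'$ starts where $e$ ends, then $C_{e,l(e)}\to C_{e',1}$. There are no other coincidences or nodes. The line $C_o=C_{e_o,1}$ has no predecessor and one successor.

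\smallskip
\emph{Step 3: the degree bounds.}
Let $\eta\in(0,\frac12)$ be a rational parameter. On $\R^m\times\R$, with coordinates $(s,c)$, define
\[
\widehat T_e(s,c)=\big(T_es,\ w_{\varepsilon(e)}(T_es)+\eta^{l}c\big),\qquad l=l(e).
\]
By \eqref{signs}, this map sends $\Omega\times[0,1]$ into $\Omega_{\varepsilon(e)}\times[0,1]$. Put $\lambda_0=c$ and $\lambda_j=v_j(s)+\eta^jc$ for $1\leq j\leq n$. Further put
\[
\lambda_{e,j}=v_{e,j}(s)+\eta^jc\quad(1\leq j\leq l),\qquad
\lambda_{e,l+j}=\lambda_j\circ\widehat T_e\quad(0\leq j\leq n).
\]
The two formulas for $\lambda_{e,l}$ agree. All these functions are non-negative on $\Omega\times[0,1]$. For every $j$, the difference $\lambda_{e,j}-\eta^jc$ is an affine function of $s$ alone, and it tends to $v_{e,j}$ as $\eta\to0$.

Let $C=C_{e,j}$, and consider the map
\[
\Lambda_{e,j}=(\lambda_{e,j+1},\dots,\lambda_{e,j+n-1}):\R^m\times\R\to\R^{n-1}.
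\]
In the variables $s$ and $\tilde c=\eta^{j+1}c$, it converges as $\eta\to0$ to the affine isomorphism
\[
(s,\tilde c)\mapsto\big(v_{e,j+1}(s)+\tilde c,\ v_{e,j+2}(s),\dots,v_{e,j+n-1}(s)\big),
\]
while $\eta\lambda_{e,j}$ converges to $\tilde c$. For small $\eta$ and $C\neq C_o$ we may therefore define
\[
\beta_C=\lambda_{e,j}\circ\Lambda_{e,j}^{-1}.
\]
This is unambiguous on shared lines: it equals $\lambda_1\circ(\lambda_2,\dots,\lambda_n)^{-1}$ for $j=1$, and $\lambda_0\circ(\lambda_1,\dots,\lambda_{n-1})^{-1}$ for $j=l$. As $\eta\to0$, the function $\eta\beta_C$ converges to the affine function $\ell_C$ given by
\begin{equation}\label{limit}
\ell_C\big(u_1,v_{e,j+2}(s),\dots,v_{e,j+n-1}(s)\big)=u_1-v_{e,j+1}(s).
\end{equation}
All slopes of $\ell_C$ are positive, because $(v_{e,j+1},\dots,v_{e,j+n-1})$ is a positive tuple. On the remaining line we set $\ell_{C_o}=|u|-m$ and $\beta_{C_o}=\ell_{C_o}/\eta$.

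The functions $\beta_C$ determine $\phi_C$, $F_C$ and $\kappa_C$ as in Section 2. By construction,
\begin{equation}\label{transport}
F_{C_{e,j+1}}\circ\Lambda_{e,j}=\Lambda_{e,j+1}\quad(1\leq j<l),\qquad
F_{C_{e',1}}\circ\Lambda_{e,l}=\Lambda_{e',1}\circ\widehat T_e ,
\end{equation}
where $e'$ is any edge starting at the endpoint of $e$.

Let $B\subseteq[0,1]^d$ be a product of closed intervals with rational endpoints. Define $g_{C_o}(u)$ to be the distance from $(u_1,\dots,u_m)$ to $B\times\{0\}$ in the maximum norm. If $C$ is the last line of the edges ending at $q_1$, define $g_C$ by
\[
g_C\big(\lambda_1(s,c),\dots,\lambda_{n-1}(s,c)\big)=\max(0,-\psi(s)).
\]
For all other lines put $g_C=0$. Finally, define $\delta_C$ by the formula in \eqref{directed}.

Each $g_C$ is a maximum of finitely many rational affine functions. Their coefficients, and those of the $\phi_C$, remain bounded as $\eta\to0$, uniformly in $B$. Hence $\eta\delta_C$ is a minimum of rational affine functions which all converge to $\ell_C$, and $\kappa_C\to\infty$. Fix a positive integer $H$ such that $\ell_C(u)\geq1$ for all $C$ whenever $u\geq0$ and $|u|\geq H$. For small $\eta$, the conditions (N2), (N3) and \eqref{directed} then hold.

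We need one more condition. Let $e\neq\tilde e$ be edges with the same endpoint, and let $\widetilde C=C_{\tilde e,\,l(\tilde e)-1}$. For small $\eta$ we have
\begin{equation}\label{other}
\delta_{\widetilde C}\big(0,\lambda_1(s,c),\dots,\lambda_m(s,c)\big)\geq NH
\quad\text{on }\Omega_{\varepsilon(e)}\times[0,1].
\end{equation}
Indeed, by \eqref{limit}, $\eta$ times the left-hand side converges uniformly to $-w_{\varepsilon(\tilde e)}(s)$, which is positive by \eqref{signs}. We fix one value of $\eta$ for which all these conditions hold for every $B$. This gives a network for each $B$, and we denote the associated objects by $R^B_k$ and $\Sigma_C^B$.

\smallskip
\emph{Step 4: the exponents along $C_o$.}
For $\xi\in[0,1]^d$ put
\[
u(\xi)=\Lambda_{e_o,1}\big((\xi,0),0\big)=(\xi,0,\dots,0,m-|\xi|).
\]
We claim that $|u|\geq m$ on $\Sigma^B_{C_o}$, and that
\begin{equation}\label{root}
\Sigma^B_{C_o}\cap\{|u|=m\}=\{u(\xi)\mid\xi\in K\cap B\}.
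\end{equation}
The \emph{orbit} of $u(\xi)$ consists of the points obtained from it by applying the maps $F_C$ along directed chains of lines starting at $C_o$. By \eqref{transport}, its points on $C_{e,j}$ are of the form
\[
\Lambda_{e,j}\big(\widehat T_\gamma((\xi,0),0)\big),
\]
where $\gamma$ is a path from $o$ to the starting point of $e$, and all these points occur. They are non-negative. By \eqref{K2}, the functions $g_C$ vanish on the whole orbit if and only if $\xi\in K\cap B$.

Since $C_o$ has no predecessor, $h_{C_o}(u)=(|u|-m)/\eta$. Lemma \ref{tight} gives $|u|\geq m$ on $\Sigma^B_{C_o}$. If equality holds, then $g_{C_o}(u)=0$, so $u=u(\xi)$ with $\xi\in B$. Applying the lemma repeatedly, we find that the $g_C$ vanish on the orbit of $u$. Hence $\xi\in K$.

Conversely, let $\xi\in K\cap B$. It suffices to show that the family $(\Sigma^B_C)$ remains consistent when the orbit of $u(\xi)$ is added to it. Let $u$ be a point of the orbit on a line $C$. At the node with a successor $C'$ we choose $a_p=\phi_{C'}(u)$, which leads to the orbit point $F_{C'}(u)$. If $C\neq C_o$, then $u=F_C(u^-)$ for an orbit point $u^-$ on some predecessor. At the node with this predecessor we choose $a_p=\beta_C(u)$, which leads back to $u^-$. These numbers are coordinates of orbit points, so they are non-negative. If $C$ has a second predecessor $\widetilde C$, we choose $a_p=0$ at the corresponding node. This leads to a point of $\Sigma^B_{\widetilde C}$, by \eqref{other} and \eqref{safe}. Since $g_C(u)=0$, and $\beta_{C_o}(u(\xi))=0$, the sum of the $a_p$ equals $\delta_C(u)$ in every case. This proves \eqref{root}.

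\smallskip
\emph{Step 5: the flag.}
Let $(x,y)$ be the coordinates attached to $C_o$, and let $x_0$ be the coordinate of a point of $C_o$ other than its node $p$. On the blow-up of $\A^n$ along $C_o$ we have local coordinates
\[
\zeta_1=y_{n-1},\qquad\zeta_{j+1}=y_j/y_{n-1}\quad(1\leq j\leq m),\qquad\zeta_n=x-x_0 .
\]
Let $\nu$ be the valuation of the flag $\{\zeta_1=\dots=\zeta_i=0\}$. For a non-zero polynomial $f$ we have
\[
\nu(f)=\big(|u|,\ u_1,\dots,u_m,\ \ord_{x_0}f_{C_o,u}\big)
\]
for some $u$ with $f_{C_o,u}\neq0$ and $|u|=\mult_{C_o}(f)$. Let $\Delta^B$ be the closure of the set of all $\nu(f)/k$ with $0\neq f\in R^B_k$. By Proposition \ref{network} it is the Okounkov body of a big $\Q$-divisor, so it is compact.

We use Proposition \ref{network}(1), the degree bound on $f_{C_o,u}$ and the lower semicontinuity of $a_{C_o,p}$. They show that every point of $\Delta^B$ has the form $(|u|,u_1,\dots,u_m,t_n)$ with
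\[
u\in\Sigma^B_{C_o},\qquad 0\leq t_n\leq\delta_{C_o}(u)-a_{C_o,p}(u).
\]
If $|u|=m$, the upper bound for $t_n$ is zero by Lemma \ref{tight}. So Step 4 gives $t_1\geq m$ on $\Delta^B$, and
\begin{equation}\label{inclusion}
\Delta^B\cap\{t_1=m\}\subseteq\{m\}\times(K\cap B)\times\{0\}^{n-d-1}.
\end{equation}
If $K\cap B\neq\emptyset$, then the left-hand side is non-empty, by \eqref{root} and Proposition \ref{network}(2).

Write $\Delta$ for the body obtained from $B=[0,1]^d$. Shrinking $B$ decreases $\delta_{C_o}$ and changes nothing else, so $\Delta^B\subseteq\Delta$ for all $B$. Given $\xi\in K$, take smaller and smaller boxes containing $\xi$. We obtain points of $\Delta$ converging to $(m,\xi,0)$. Hence equality holds in \eqref{inclusion} for $B=[0,1]^d$.

Let $X_0$ and $D_0$ be given by Proposition \ref{network} for this $B$. Blow up $X_0$ along the closure of $C_o$. By further blow-ups away from the point $\zeta=0$, we obtain a smooth projective variety $X$ on which the closures $Y_i$ of the members of our flag are smooth (compare \cite[Remark 1.2]{KLM}). Let $D$ be the pull-back of $D_0$ minus $mY_1$. All sections of $kD_0$ vanish to order at least $km$ along $Y_1$. Therefore $D$ is big and $\Delta_{Y_\bullet}(X;D)=\Delta-(m,0,\dots,0)$, as required.
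\end{proof}

\section{Conditions on rational sections of Okounkov bodies}

Two points remain before we can prove Theorem B. We must put every effectively closed set in the form \eqref{K}, and we must pass from big $\Q$-divisors to ample line bundles.

\begin{proposition}\label{encoding}
Every effectively closed convex set $K\subseteq[0,1]^d$ has the form \eqref{K} with $r=d+7$.
\end{proposition}

\begin{proof}
To a word $\omega=\omega_1\cdots\omega_j$ in the alphabet $\{-1,0,1\}^{d+1}$ we associate the affine function
\[
\ell_\omega(\xi)=\sum_{i=1}^j2^{-i}\langle\omega_i,(1,\xi)\rangle .
\]
On $[0,1]^d$ it is at least $-(d+1)$. Every rational affine function has a positive multiple of this form: clear denominators, divide by a large power of $2$, and expand the coefficients in base $2$. So there is a recursively enumerable language $\mathcal W$ such that
\[
K=\{\xi\in[0,1]^d\mid\ell_\omega(\xi)\geq0\text{ for all }\omega\in\mathcal W\}.
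\]

Every recursively enumerable language is accepted by a two-counter machine (\cite{Mi}, \cite[Section 8.5]{HMU}). Such a machine can be described by a finite directed graph with marked vertices $q_0$ and $q_1$, acting on two counters $c_1,c_2\in\N$ which start at zero. Each edge carries one instruction. It may read a specified letter, increase a counter by one, decrease a positive counter by one, or check that a counter is zero, or that it is non-zero. The accepted words are those read along paths from $q_0$ to $q_1$ on which every instruction can be carried out.

Following Minsky, we store the counters in the number $a=2^{c_1}3^{c_2}$. Each instruction on the counters is then a finite union of rules of the form
\[
\text{if $a=Pz+Q$ with $z\in\N$, replace $a$ by $P'z+Q'$.}
\]
For example, decreasing $c_1$ is the rule $2z\mapsto z$, and checking $c_2=0$ is the union of $3z+1\mapsto3z+1$ and $3z+2\mapsto3z+2$.

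We carry out these rules on two integer registers $(a,b)$, which start at $(1,0)$ and are allowed to become negative. Each rule is replaced by a small graph performing the following operations in order:
\begin{enumerate}
\item add $(-Q,0)$, and then add $(-P,1)$ any number of times;
\item test whether $a=0$;
\item add $(P',-1)$ any number of times;
\item test whether $b=0$, and then add $(Q',0)$.
\end{enumerate}
We obtain a finite graph $G$ in which each edge reads a letter, adds a fixed vector to $(a,b)$, or tests whether a register is zero. The words of $\mathcal W$ are exactly those read along paths from $q_0$ to $q_1$ on which all tests succeed.

Now follow an arbitrary path $\gamma$ from $q_0$, continuing even if tests fail. Let $\omega$ be the word read, $j$ its length, and $(a,b)$ the final contents of the registers. Let $\Theta$ be the sum, over all tests on $\gamma$, of the square of the value tested. Consider the vector
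\[
\big(1,\ a,\ b,\ a^2,\ b^2,\ 2^{-j-1}(1,\xi),\ \ell_\omega(\xi)+(d+1)\Theta\big)\in\R^{d+7}.
\]
Appending an edge $e$ to $\gamma$ transforms this vector by a rational matrix $A_e$ which depends only on $e$, and which is lower triangular with positive diagonal. For the empty path the vector is an injective rational affine function $\iota(\xi)$. Let $\sigma$ be the last coordinate. If all tests on $\gamma$ succeed, then $\sigma(A_\gamma\iota(\xi))=\ell_\omega(\xi)$. Otherwise $\Theta\geq1$, and $\sigma(A_\gamma\iota(\xi))\geq0$ on the whole cube. Hence \eqref{K} defines $K$.
\end{proof}

\begin{proposition}\label{ample}
Let $D$ be a big $\Q$-divisor on a smooth projective variety $X$ of dimension $n\geq2$ with an admissible flag $Y_\bullet$. Suppose that $t_n$ vanishes on $\Phi=\Delta(D)\cap\{t_1=0\}$. Then $X\times\PP^1$ carries an ample line bundle $A$ and an admissible flag such that the maximum $\mu$ of $t_1$ on $\Delta(A)$ is rational and
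\[
\Delta(A)\cap\{t_1=\mu,\ t_2=0\}=\{\mu\}\times\Phi .
\]
\end{proposition}

\begin{proof}
Choose a positive integer $b$ such that $bD$ is integral, and an ample integral divisor $L$ such that $b(L-D)$ is very ample. Put $A=L\boxtimes\OO(1)$ and $\mu=1/b$. Let $Y'_1$ be a general member of $|b(L-D)\boxtimes\OO(b)|$, with projection $p:Y_1'\to X$. By Bertini's theorem, $Y'_{i+1}=p^{-1}(Y_i)$ is smooth and irreducible for $0\leq i<n$. Moreover $p$ is finite and \'etale of degree $b$ over a neighbourhood of $Y_n$. We complete the flag with a point $Y'_{n+1}$ of $p^{-1}(Y_n)$.

Intersecting with a general fibre $\PP^1$ shows that $t_1\leq\mu$ on $\Delta(A)$. The class $A-\mu Y_1'$ is the pull-back of $D$, and we claim that
\begin{equation}\label{sandwich}
\{\mu\}\times\Delta(D)\ \subseteq\ \Delta(A)\cap\{t_1=\mu\}\ \subseteq\ \{\mu\}\times\Delta(p^*D).
\end{equation}
The first inclusion follows by pulling back effective divisors and adding $\mu Y_1'$, since $p$ is \'etale at $Y'_{n+1}$. For the second, let $E_j\sim_\Q A$ be effective with $\nu(E_j)\to(\mu,t)$. The effective divisors $(E_j-\nu_1(E_j)Y'_1)|_{Y_1'}$ have valuations tending to $t$ and classes tending to the big class $p^*D$. The global Okounkov cone of $Y_1'$ is closed, and its fibre over a big rational class is the Okounkov body of that class \cite[Theorem B]{LM}. Hence $t\in\Delta(p^*D)$.

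By \eqref{sandwich}, it remains to show that $\Delta(p^*D)\cap\{t_1=0\}\subseteq\Phi$. If $E\sim_\Q p^*D$ is effective, then so is $\frac1bp_*E\sim_\Q D$. Analytically near $Y_n$, the divisor $p_*E$ is the sum of the germs of $E$ at the $b$ points over $Y_n$. These germs have the same first $n-1$ orders of vanishing, because $p^{-1}(Y_i)$ is irreducible for $i<n$. Thus
\[
\nu_i\big(\tfrac1bp_*E\big)=\nu_i(E)\quad(i<n),\qquad\nu_n\big(\tfrac1bp_*E\big)\geq\tfrac1b\nu_n(E).
\]
By compactness, for each $t\in\Delta(p^*D)$ there is $t'\in\Delta(D)$ with $t'_i=t_i$ for $i<n$ and $t'_n\geq t_n/b$. If $t_1=0$, then $t'\in\Phi$, so $t_n'=0$. It follows that $t_n=0$ and $t=t'\in\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that (1) holds. Okounkov bodies are homogeneous in the divisor, so after dividing $K$ by a positive integer we may assume $K\subseteq[0,1]^d$. Propositions \ref{encoding} and \ref{faces} then give (3). Proposition \ref{ample} shows that (3) implies (4), and (4) clearly implies (2).

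Suppose finally that $K=\iota^{-1}(\Delta)$ as in (2). Run the algorithm of Theorem A with $\epsilon=1/j$ for $j=1,2,\dots$. It lists rational polytopes $Q$ whose intersection is $\Delta$. Composing their defining inequalities with $\iota$ gives a list of rational inequalities defining $K$. This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary C]
The segment $[0,\theta]$ is effectively closed exactly when one can list rational upper bounds for $\theta$ with infimum $\theta$. So the first assertion is the case $d=1$ of Theorem B. For the second we use Specker's example \cite{Sp}. Let $S$ be a set of positive integers which is recursively enumerable but not decidable, and put $\theta=1-\sum_{j\in S}4^{-j}$. This number is the infimum of a computable sequence, but it cannot be computed to arbitrary precision. Consequently $\Q\cap[0,\theta]$ is undecidable, since otherwise bisection would compute $\theta$. Now apply condition (4) of Theorem B to $[0,\theta]$.
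\end{proof}

\begin{remark}
The subspaces in Theorem B cannot in general be chosen to meet the interior of the Okounkov body. If the image of $\iota$ meets the interior, then the preimages of the polytopes $P$ and $Q$ of Theorem A both converge to the section. The section can then be computed to any precision, which is false for the segment $[0,\theta]$ above.
\end{remark}

\begin{remark}\label{sharp}
The dimension $d+10$ in Theorem B(3) cannot be lowered to $d+1$. Suppose that $\dim X=d+1$ and $\Delta(D)\cap\{t_1=0\}=\{0\}\times[0,\theta]^d$, with $\theta$ as above. For small rational $t\geq0$, the body $\Delta(D-tY_1)$ is a translate of $\Delta(D)\cap\{t_1\geq t\}$. So the function $V(t)=\vol_X(D-tY_1)$ has right derivative $-(d+1)!\,\theta^d$ at $0$. Near $0$, the function $V^{1/(d+1)}$ is concave \cite{LM} and differentiable \cite{BFJ}. Its values at rational points can be computed as in the proof of Theorem A. Its derivative at $0$ is the common limit of the left and right difference quotients, and lies between them, so it is computable. Then $\theta$ would be computable, a contradiction.
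\end{remark}

\end{document}
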